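\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\id}{{\rm id}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\SLt}{\widetilde{SL}(2,\R)}
\newcommand{\e}{\varepsilon}
\newcommand{\bd}{{\sc Proof}.\ \ }

\title[Groups of real analytic diffeomorphisms acting on one-manifolds]
{Actions of groups of real analytic diffeomorphisms on one-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
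Let $M$ be a closed connected real analytic manifold of dimension at least two. We prove that the identity component of the group of its real analytic diffeomorphisms has no nontrivial action on the circle by $C^1$ diffeomorphisms, and none on the line by $C^2$ diffeomorphisms. The actions are not assumed to be continuous.
\end{abstract}

\maketitle

\section{Introduction}

Can the diffeomorphism group of a manifold act on a manifold of smaller dimension? The question goes back to \'E. Ghys \cite{G}. For a connected manifold $M$ and $0\le r\le\infty$, write $\Diff^r_c(M)_0$ for the group of $C^r$ diffeomorphisms joined to the identity by a compactly supported isotopy. K. Mann \cite{M} excluded actions of these groups on one-manifolds by $C^2$ diffeomorphisms, and E. Militon \cite{Mi} excluded actions by homeomorphisms when $r=0$. Mann's theorem was then sharpened twice, in \cite{Ma} and \cite{CM}.

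\begin{theorem}\label{tma} {\rm (S. Matsumoto)}
Suppose $\dim(M)\ge2$ and $r\ne\dim(M)+1$. Then $\Diff^r_c(M)_0$ has no nontrivial homomorphism to $\Diff^1(S^1)$ or to $\Diff^1(\R)$.
\end{theorem}

\begin{theorem} {\rm (L. Chen and K. Mann)}
The same is true for the targets $\Diff^0(S^1)$ and $\Diff^0(\R)$.
\end{theorem}

For $r=\infty$ and smooth actions, targets of higher dimension were treated by S. Hurtado \cite{H}. All these works start from the fact that diffeomorphisms with disjoint supports commute. They therefore say nothing about the remaining regularity $r=\omega$, where every nontrivial element has full support. That case is the subject of this paper.

A noncompact connected manifold has no nontrivial analytic diffeomorphism of compact support. So from now on $M$ is a closed connected real analytic manifold of dimension $n$, and
$$\GG=\Diff^\omega(M)_0$$
is the group of its analytic diffeomorphisms that are smoothly isotopic to the identity.

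\begin{theorem}\label{T}
Suppose $n\ge2$. Then every homomorphism from $\Diff^\omega(M)_0$ to $\Diff^1(S^1)$ or to $\Diff^2(\R)$ is trivial.
\end{theorem}

The group $\GG$ lies in all the groups $\Diff^r(M)_0$, and these are simple for $r\ne n+1$. For closed manifolds, Theorem \ref{T} thus contains Mann's theorem and the circle case of Theorem \ref{tma}. On the line we need one more derivative than Theorem \ref{tma} does. We do not know whether Theorem \ref{T} holds for the target $\Diff^1(\R)$, or for $\Diff^0(S^1)$.

In place of subgroups with small support, we use subgroups whose orbits are one dimensional. Their construction on an arbitrary $M$ is the central step. The one used for the circle is the following.

\begin{theorem}\label{TH}
Suppose $n\ge2$. Then $\GG$ contains a copy of the group $H$ of the transformations $x\mapsto\lambda x+v$ of the plane, where $\lambda>0$ and $v\in\R^2$.
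\end{theorem}

As in \cite{Ma}, the $C^1$ hypothesis enters through the Baumslag-Solitar relation. In a faithful action on $S^1$, it forces a nontrivial element of $H$ to be the identity on an arc. This leads to commutation relations which analytic diffeomorphisms cannot satisfy.

Section 2 shows that a nontrivial homomorphism defined on $\GG$ is injective. The subgroups are constructed in Section 3. Sections 4 and 5 deal with the circle, and Section 6 with the line.

We make free use of two facts from \cite{Ca,Gr}. A real analytic manifold embeds analytically in a Euclidean space, so that smooth maps can be approximated by analytic ones. Coherent analytic sheaves on it have no higher cohomology (Theorem B).

\section{Reduction to injective homomorphisms}

\begin{proposition}\label{simple}
The group $\GG$ is simple.
\end{proposition}

M. Herman \cite{He} proved this for tori, and T. Tsuboi \cite{Ts} proved perfectness for manifolds with suitable circle actions. We need every $M$, so we give a proof. It borrows the fixed point scheme of J. Mather \cite{Mat}, with the width of the domain of analyticity as the quantity to be improved.

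Embed $M$ in $\R^L$, and let $\MM\subset\C^L$ be a small complexification of $M$, invariant by complex conjugation. The nearest point projection to $M$ extends to a holomorphic retraction $\Pi$ of a neighbourhood of $\MM$ onto $\MM$. Let $P_z$ be its derivative at $z\in\MM$, and put $\beta(z)=\Pi({\rm Re}\,z)$. Any $z\in\MM$ has the form
\begin{equation}\label{e1}
z=\beta(z)+iy+O(|y|^2),\qquad y\in T_{\beta(z)}M .
\end{equation}
For a small positive function $w$ on $M$ and an analytic map $f:M\to M$, set
$$\Omega(w)=\{z\in\MM\mid |\im z|<w(\beta(z))\},\qquad \|f\|_w=\sup_{z\in\Omega(w)}|f(z)-z|.$$
Here $\|f\|_w=\infty$ if $f$ does not extend holomorphically to $\Omega(w)$. If $\|f\|_w$ is small enough, then $f\in\GG$. Holomorphic maps and vector fields in this section are real on $M$. Continuity refers to uniform convergence on the indicated domains.

For smooth $w>0$, the function $|\im z|^2/w(\beta(z))^2$ is strictly plurisubharmonic near $M$. Hence $\Omega(\e w)$ is Stein for small $\e$. The first lemma is a version of the splitting lemma of F. Forstneri\v c \cite[Theorem 4.1]{F}.

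\begin{lemma}\label{split}
Let $w_1,w_2$ be smooth positive functions such that $\{w_1<w_2\}$ and $\{w_2<w_1\}$ have disjoint closures. Put $w=\min(w_1,w_2)$, and let $0<\theta<1$. For any small $\e$ there are $\delta,C>0$ such that every $f$ with $\|f\|_{\e w}<\delta$ is a product $f_1f_2$, where $f_j$ depends continuously on $f$ and
$$\|f_j\|_{\theta\e w_j}\le C\|f\|_{\e w}.$$
\end{lemma}

\bd
For $\theta\le s\le1$ put $\Omega_j^s=\Omega(s\e w_j)$ and $\Omega^s=\Omega_1^s\cap\Omega_2^s$. The function $\max(w_1,w_2)$ is smooth, so $\Omega_1^s\cup\Omega_2^s$ is Stein. H\"ormander's estimate \cite[VIII.6.5]{D}, with a large multiple of $|z|^2$ as weight, gives a linear solution operator for $\bar\partial$ on the closed $(0,1)$-forms of this union, whose $L^2$ norm is bounded independently of $s$.

Take a smooth function on $M$ which is $0$ near the closure of $\{w_2<w_1\}$ and $1$ near that of $\{w_1<w_2\}$, and let $\chi$ be its composition with $\beta$. For a bounded holomorphic map $\xi:\Omega^s\to\C^L$, solve $\bar\partial u=\xi\,\bar\partial\chi$ on the union. Then $\xi_1=\chi\xi-u$ and $\xi_2=(1-\chi)\xi+u$ are holomorphic on $\Omega_1^s$ and $\Omega_2^s$, and their sum is $\xi$. Averaging $\xi_j(z)$ with $\overline{\xi_j(\bar z)}$ makes them real on $M$. If $\eta=\sup|\xi|$, the mean value inequality gives $|\xi_j|\le C\sigma^{-n}\eta$ on $\Omega_j^{s-\sigma}$.

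Apply this to $\xi=f-\id$, and put $b_j=\Pi\circ(\id-\xi_j)$. Up to quadratic terms, $b_j(z)=z-P_z\xi_j(z)$ and $f(z)=z+P_z\xi(z)$. By the Cauchy inequalities, if $\sigma^{-n-1}\eta$ is small, then $b_1fb_2$ is defined on $\Omega^{s-3\sigma}$ and
$$|b_1fb_2-\id|\le C\sigma^{-2n-1}\eta^2\quad\mbox{on }\Omega^{s-3\sigma}.$$

Iterate the step $f\mapsto b_1fb_2$, starting at $s=1$ and using $\sigma_k=(1-\theta)2^{-k}/12$ for $k\ge0$. Then $s$ stays above $(1+\theta)/2$, and the errors satisfy $\eta_{k+1}\le C2^{(2n+1)k}\eta_k^2$. For small $\eta_0$, induction gives $\eta_k\le4^{-(n+1)k}\eta_0$. On $\Omega_j^{(1+\theta)/2}$ we get $|b_j^{(k)}-\id|\le C2^{-k}\eta_0$. So the products
$$B_1=\cdots b_1^{(1)}b_1^{(0)},\qquad B_2=b_2^{(0)}b_2^{(1)}\cdots$$
converge on slightly smaller domains, uniformly in $f$, and $B_1fB_2=\id$. Take $f_j=B_j^{-1}$.
\qed

\medskip
Fix a nontrivial normal subgroup $K$ of $\GG$.

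\begin{lemma}\label{widen}
For any small $\e$ there are $\delta,C>0$ and a continuous map $\Psi$, defined for $\|f\|_\e<\delta$, such that $\Psi(f)\in fK$ and $\|\Psi(f)\|_{3\e}\le C\|f\|_\e$.
\end{lemma}

\bd
Since $\GG$ is dense in $\Diff^\infty(M)_0$, the closure of $K$ is normal in that group, which is simple \cite{Th1}. So $K$ is dense. We can therefore choose an open cover $O_1,\dots,O_m$ of $M$ and elements $g_j\in K$ with $\|(D_xg_j)^{-1}\|<1/10$ for $x\in O_j$. Let $\Lambda>1$ be larger than $10\|(D_xg_j)^{-1}\|$ for all $j$ and all $x\in M$.

We claim that $f=f_1\cdots f_m$ with $\|f_j\|_{\e w_j/2}\le C\|f\|_\e$, for smooth functions $w_j\ge1$ that are equal to $\Lambda$ outside $O_j$. Put $A_j=M\setminus\bigcup_{i>j}O_i$ and $w'_0=1$. Suppose that $w'_{j-1}$ has values in $[1,\Lambda]$ and equals $\Lambda$ on an open neighbourhood $W$ of $A_{j-1}$. The compact sets $M\setminus(O_j\cup W)$ and $A_j\setminus W$ are disjoint. Take cutoff functions $\chi,\chi'$ with disjoint supports, equal to $1$ near the first and the second set respectively, and put
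$$w_j=w'_{j-1}+\chi(\Lambda-w'_{j-1}),\qquad w'_j=w'_{j-1}+\chi'(\Lambda-w'_{j-1}).$$
Then $\min(w_j,w'_j)=w'_{j-1}$, and $w_j'=\Lambda$ near $A_j$. Set $w_m=w'_{m-1}$. The claim follows by applying Lemma \ref{split}, with $\theta^m=1/2$, to the pairs $(w_j,w'_j)$ for $j=1,\dots,m-1$ in turn.

We have $w_j(x)\ge10\|(D_xg_j)^{-1}\|$ everywhere. By (\ref{e1}), for small $\e$ the map $g_j^{-1}$ sends $\Omega(4\e)$ into a compact subset of $\Omega(\e w_j/2)$. Hence $\|g_jf_jg_j^{-1}\|_{4\e}\le C\|f\|_\e$. Define
$$\Psi(f)=(g_1f_1g_1^{-1})\cdots(g_mf_mg_m^{-1}).$$
This map has the required properties.
\qed

\medskip
Given a small $\e_0$, call a curve $c_t$ in $K$ {\em admissible} if $c_0=\id$ and $c_t(z)$ is holomorphic in $(t,z)$ near $\{0\}\times\overline{\Omega(\e_0)}$. The initial velocities of the admissible curves form a vector space $\kk$. Take $g\in K$ and an analytic vector field $\zeta$ with $g_*\zeta\ne\zeta$, and fix $\e_0$ so small that the commutator $[\exp t\zeta,g]$ is admissible. Then $\kk\ne0$.

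\begin{lemma}\label{dense}
For small $\e$, any holomorphic vector field on $\Omega(3\e)$ is a uniform limit on $\Omega(2\e)$ of elements of $\kk$.
\end{lemma}

\bd
Let $\OO$ and $\VV$ consist of the functions and the vector fields that are holomorphic near $\overline{\Omega(\e_0)}$. For $\xi\in\kk$, $\zeta_i\in\VV$ and small $s_i$, the field $(\exp s_1\zeta_1)_*\cdots(\exp s_k\zeta_k)_*\xi$ belongs to $\kk$. Differentiating in the $s_i$, we see that the Lie ideal $\kk'$ of $\VV$ generated by $\kk$ lies in the uniform closure of $\kk$.

We now use bracket identities of the kind found in \cite{Gb}. Take $\xi\in\kk'$ and $a\in\OO$ such that $\xi'=(\xi\xi a)\xi$ is nonzero. Note that $(\xi a)\xi=[\xi,a\xi]\in\kk'$. For $b\in\OO$ and $\zeta\in\VV$,
\begin{align*}
2b\xi'&=[\xi,b(\xi a)\xi]-[(\xi a)\xi,b\xi],\\
(\xi'b)\zeta&=[\xi',b\zeta]-[b\xi',\zeta]-(\zeta b)\xi'.
\end{align*}
So the ideal $I=\{c\in\OO\mid c\VV\subset\kk'\}$ is nonzero. It is stable under differentiation by $\VV$, because $(\zeta c)\zeta'=[\zeta,c\zeta']-c[\zeta,\zeta']$. A nonzero analytic function has finite order at each point, so $I$ has no common zero on $M$. A sum of squares gives $c\in I$ without zeros on $\Omega(3\e)$, for small $\e$.

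Let $\xi$ be a holomorphic vector field on $\Omega(3\e)$. Sublevel sets of a strictly plurisubharmonic exhaustion have the Runge property \cite[Theorem 5.2.8]{Ho}. So $\xi/c$ is approximated on $\Omega(2\e)$ by maps $h\in\OO^L$. The fields $c(z)P_zh(z)$ lie in $\kk'$ and approximate $\xi$.
\qed

\medskip
{\sc Proof of Proposition \ref{simple}}.\ \
We show that for any small $\e$ there is $\eta>0$ such that $\|f\|_{2\e}\le\eta$ implies $f\in K$. This suffices. Indeed, any element of $\GG$ is joined to the identity by an isotopy $f_t$ analytic on $[0,1]\times M$, and the coset $f_tK$ will be locally constant in $t$.

Let $\mathcal E$ be the Banach space of bounded holomorphic maps $\Omega(2\e)\to\C^L$, and $\mathcal B$ its closed ball of radius $\eta$. For $u\in\mathcal B$, put
$$h_u=\Pi\circ(\id+u),\qquad \psi_u=\Psi(fh_u)-\id .$$
On $\Omega(3\e)$ we have $|\psi_u|\le C\eta$ and $\psi_u=P\psi_u+O(\eta^2)$, with constants independent of $f$, $u$ and $\eta$. By Montel's theorem, the vector fields $P\psi_u/\eta$ lie in a fixed compact subset of $\mathcal E$, which is contained in the closure of $\kk$ by Lemma \ref{dense}. Cover this subset by open balls of radius $1/2$ centered at $\xi_1,\dots,\xi_q\in\kk$, and let $c^j_t$ be admissible curves with these velocities. A partition of unity gives continuous functions $t_j(u)\in[0,\eta]$ with $\|P\psi_u-\sum_j t_j(u)\xi_j\|\le\eta/2$. Define
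$$T(u)=c^1_{-t_1(u)}\cdots c^q_{-t_q(u)}\Psi(fh_u)-\id .$$
Then $\|T(u)\|\le\eta/2+O(\eta^2)$, so $T(\mathcal B)\subset\mathcal B$ for small $\eta$. The map $T$ is continuous. Its image is bounded on $\Omega(3\e)$, hence relatively compact. By Schauder's theorem, $T$ has a fixed point $u$. Then $\id+u$ takes values in $\MM$, so $h_u=\id+u\in fh_uK$. Therefore $f\in K$.
\qed

\section{Construction of two subgroups of $\GG$}

From here on $n\ge2$. Let $\Sigma=\C\cup\{\infty\}$, with coordinate $z=|z|e^{i\theta}$. Put
$$v_0=\frac{1-|z|^2}{1+|z|^2},\qquad v_1+iv_2=\frac{2z}{1+|z|^2},\qquad \rho=1-v_0^2=v_1^2+v_2^2 .$$
Let $E$ and $\Theta$ be the generators of the flows $z\mapsto e^tz$ and $z\mapsto e^{it}z$. All these objects are real analytic on $\Sigma$.

\begin{proposition}\label{map}
There is an analytic map $F$ from $M$ onto $\Sigma$ such that $E$ and $\rho^3\Theta$ lift to analytic vector fields $\tilde E$ and $\tilde\Theta$ on $M$.
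\end{proposition}

No relation between the two lifts is claimed. We first map $M$ generically to a sphere $S$. Then we send all the critical values to one point of $\Sigma$, in the spirit of the branched coverings of Alexander and Belyi.

Recall from \cite{GG,L} that a generic smooth map from $M$ to a surface has only folds and cusps as singularities. Their normal forms are
\begin{equation}\label{e2}
(x,z)\mapsto\Big(x,\sum_{i}\pm z_i^2\Big),\qquad
(x,z)\mapsto\Big(x,\ z_1^3+xz_1+\sum_{i\ge2}\pm z_i^2\Big),
\end{equation}
where $z\in\R^{n-1}$. The singular set is a closed curve, possibly disconnected. Its image, the discriminant, has only ordinary cusps and transverse double points. These conditions are open. For an analytic map the coordinates in (\ref{e2}) can be taken analytic.

Fix a generic smooth map $\pi_0$ from $M$ to a smooth $2$-sphere $S$, with singular set $C$ and discriminant $\Delta$.

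\begin{lemma}\label{sphere}
There are an analytic structure on $S$, in which $\Delta$ is an analytic curve, and an analytic map $U:S\to\Sigma$, which is a local diffeomorphism on a dense open set, such that $E$ and $\rho^3\Theta$ lift to analytic vector fields on $S$ tangent to $\Delta$.
\end{lemma}

\bd
At each cusp, the normal form gives a smooth chart in which $\pi_0|_C$ is $t\mapsto(t^2,t^3)$. Add two embedded circles which agree near the cusp with the axes $\{x=0\}$ and $\{y=0\}$, and give them the multiplicities $3$ and $2$ respectively. Add further circles so that the union $\Gamma$ of $\Delta$ and all the circles is connected and has a crossing. These circles and $\Delta$ get multiplicity $1$. Away from the cusps, all the curves are in general position. Thus $\Gamma$ is a graph, whose vertices are the cusps and the crossings, and whose faces are open discs. Orient the faces so that the orientation is reversed exactly across the circles of multiplicity $2$. This is possible since each circle separates $S$.

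{\em Vertices.} At a crossing, take a chart in which the branches are $\{x=0\}$ and $\{y=0\}$, of multiplicities $p$ and $q$. Put $Z=x^p+iy^q$ and $l=2$. At a cusp, put $p=3$, $q=2$, $l=3$ and $Z=A(x^3,y^2)$. Here $A:\R^2\to\C$ is a linear isomorphism which sends the two axes and the diagonal to the three lines $\im z^3=0$. In both cases $\im Z^l$ vanishes exactly on $\Gamma$, and its order along each branch is the multiplicity. Define
$$U=(\im Z^l)^2Z^{2l}.$$
The field $\frac1{4l}(\frac xp\partial_x+\frac yq\partial_y)$ lifts $E$ and is tangent to $\Gamma$. Using polar coordinates for $Z$, one finds
$${\rm Jac}\,U=8l^2|U|^2|Z|^{-2}\,{\rm Jac}\,Z,\qquad {\rm Jac}\,Z={\rm const}\cdot x^{p-1}y^{q-1}.$$
So ${\rm Jac}\,U$ divides $|U|^4$, and it changes sign exactly across the branches of multiplicity $2$. Replacing $Z$ by $\bar Z$ if necessary, we may assume that $U$ preserves the orientation on every adjacent face.

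{\em Edges.} Consider an open edge of multiplicity $p$, and choose one of its sides. Near either end of the edge, $|U|$ and $\arg Z^{2l}$ are analytic in the vertex chart, and vanish along the edge to the orders $2p$ and $p$. Therefore
\begin{equation}\label{e3}
U=s^{2p}e^{irs^p}
\end{equation}
for analytic functions $s$ and $r$, where $s$ is a defining function of the edge, positive on the chosen side. On the edge we have $|r|=2|Z|^{-2l}$. Thus $(s,r)$ is a chart, and $|r|$ tends monotonically to infinity at the vertex.

In this chart ${\rm Jac}\,U=2p\,s^{5p-1}$. So at both ends $(s,r)$ is positively oriented on the side $s>0$, and $r$ increases in the same direction along the edge. After shrinking the vertex charts, we can extend $(s,r)$ to a smooth chart on a thin neighbourhood of the whole open edge. Define $U$ there by (\ref{e3}). The field $\frac s{2p}\partial_s-\frac r2\partial_r$ lifts $E$ and is tangent to the edge. Again ${\rm Jac}\,U$ divides $|U|^4$.

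{\em Faces.} Now $U$ is defined near $\Gamma$, vanishes exactly on $\Gamma$, and is a local diffeomorphism elsewhere. For small $\delta$ it makes $\{0<|U|<\delta\}$ a finite covering of a punctured disc. A face has one end, so it contains exactly one component of this set. On that component $U=\zeta^k$, where $\zeta$ is a diffeomorphism onto a punctured disc. After decreasing $\delta$, extend $\zeta$ to a diffeomorphism from the face onto $\Sigma\setminus\{0\}$, and put $U=\zeta^k$. Both $E$ and $\Theta$ lift in the chart $\zeta$.

Restrict the vertex and edge charts to $\{|U|<\delta\}$. The three kinds of charts form an analytic atlas. At the points of $\Gamma$ this was seen above. At any other point of an overlap, $U$ is an analytic local diffeomorphism in both charts. The local lifts of $E$ agree, since a lift is unique on a dense set. Near $\Gamma$, the function $\rho\circ U$ is $|U|^2$ times a unit, so $\rho^2\Theta$ lifts by Cramer's rule. The lift of $\rho^3\Theta$ then vanishes on $\Gamma$.
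\qed

\begin{lemma}\label{adjust}
For this analytic structure there is a generic analytic map $\pi:M\to S$ with discriminant $\Delta$.
\end{lemma}

\bd
By the choice of the charts, $C$ has an analytic structure for which $\gamma_0=\pi_0|_C$ is analytic. Let $\pi_1:M\to S$ be analytic and $C^\infty$ close to $\pi_0$. It is generic, and its singular set $C_1$ is close to $C$. Choose an analytic diffeomorphism $C\to C_1$, close to the inclusion of $C$, which matches the cusp points and the preimages of the double points. Let $\gamma_1$ be its composition with $\pi_1$.

Identify the complement of a point of $S\setminus\Delta$ analytically with $\R^2$, and put $\gamma_\tau=(1-\tau)\gamma_0+\tau\gamma_1$ for $-1<\tau<2$. All these curves have ordinary cusps and transverse double points at the same points of $C$, and no other singularities. Let $D\subset S\times(-1,2)$ be the set which they sweep out. Locally, in analytic coordinates depending on $\tau$, the family is a constant arc, a constant pair of axes, or the constant cusp $t\mapsto(t^2,t^3)$. In particular $D$ is coherent.

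The velocity $\gamma_1-\gamma_0$ has equal values at the two preimages of a double point, and zero derivative at a cusp point. So it is locally the restriction to $D$ of a time dependent analytic vector field on $S$. By Theorem B it is so globally. The time one map $\alpha$ of that field satisfies $\alpha\circ\gamma_0=\gamma_1$. Take $\pi=\alpha^{-1}\circ\pi_1$.
\qed

\medskip
{\sc Proof of Proposition \ref{map}}.\ \
Put $F=U\circ\pi$. We show that any analytic vector field on $S$ tangent to $\Delta$ lifts through $\pi$. Local lifts differ by sections of the coherent sheaf $\ker D\pi$. By Theorem B it is therefore enough to lift near each point of $M$.

This is clear at a regular point. For a map $(x,z)\mapsto(x,y(x,z))$ as in (\ref{e2}), the field $a\partial_x+b\partial_y$ lifts if $b-a\,\partial_xy$ belongs to the ideal generated by the $\partial_{z_i}y$. For the fold, the tangent fields are generated by $\partial_x$ and $y\partial_y$. For the cusp, whose discriminant is $4x^3+27y^2=0$, they are generated by $2x\partial_x+3y\partial_y$ and $9y\partial_x-2x^2\partial_y$. All four satisfy the condition.

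Finally, $F$ has rank two somewhere, and its image is closed and invariant by the flows of $E$ and $\rho^3\Theta$. So $F$ is onto.
\qed

\medskip
We regard $v_j$, $\rho$ and $\theta$ as functions on $M$ by composing with $F$.

\medskip
{\sc Proof of Theorem \ref{TH}}.\ \
We have $\tilde Ev_0=v_0^2-1$ and $\tilde Ev_j=v_0v_j$ for $j=1,2$. Hence
$$[v_0\tilde E,v_j\tilde E]=v_j\tilde E\quad(j=1,2),\qquad [v_1\tilde E,v_2\tilde E]=0 .$$
The three fields are linearly independent, so they generate an action of the simply connected group $H$ with discrete kernel. That kernel is central, and $H$ has trivial center.
\qed

\medskip
The second subgroup will be used for the line. Let $R$ be the ring of analytic functions of $t\in[-1,1]$, and let $I_m=(1-t^2)^mR$. Let $\LL_m$ be the group of the analytic maps $[-1,1]\to\SLt$ which have the same $(m-1)$-jets at $\pm1$ as the constant map $1$. By uniqueness of path lifting, an element of $\LL_m$ is determined by its image in $SL(2,R)$. For $a,b\in I_m$ and positive $\lambda\in1+I_m$, we have the elements
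$$x(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
y(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad
h(\lambda)=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}.$$
They form divisible abelian subgroups $X_m$, $Y_m$ and $T_m$. Any element of $\LL_m$ uniformly close to $1$ can be written as $x(a)h(\lambda)y(b)$.

An analytic chart $\SLt\cong\R^3$ centered at $1$ identifies $\LL_m$ with $I_m^3$. Subdividing straight segments, we see that $\LL_m$ is generated by its elements close to $1$. For $|c|<1$, the same holds for the kernel $\LL_m^c$ of the evaluation at $c$. This evaluation maps $\LL_m$ onto $\SLt$.

\begin{proposition}\label{loop}
The group $\GG$ contains a copy of $\LL_5$.
\end{proposition}

\bd
For $|c|<1$, the level $\{v_0=c\}$ is a nonempty closed submanifold of $M$. The field $\rho^{-3}\tilde\Theta$ is tangent to it and increases $\theta$ at unit speed. Its products with $1$, $\cos2\theta$ and $\sin2\theta$ generate an action of $\SLt$ with discrete kernel. Let $g\in\LL_5$ act on this level by $g(c)$, and trivially on $\{v_0=\pm1\}$. This defines a faithful action on the set $M$.

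The functions $\rho\cos2\theta$ and $\rho\sin2\theta$ are analytic on $M$. So $x(a)$, $y(b)$ and $h(\lambda)$ act as time one maps of analytic vector fields vanishing on $\{v_0=\pm1\}$. These elements generate $\LL_5$.
\qed

\section{Fixed point set of $\Phi(V)$}

Let $V\cong\R^2$ be the translation subgroup of $H$. This section is devoted to the following statement.

\begin{proposition}\label{fix}
Let $\Phi:H\to\Diff^1_+(S^1)$ be an injective homomorphism. Then $S^1\setminus\Fix(\Phi(V))$ has finitely many components, and they are open arcs. On each of them $V$ acts transitively, and some nonzero element of $V$ acts as the identity.
\end{proposition}

We first recall the translation number.

\begin{lemma}\label{tr}
Let an abelian group $A$ act on an open interval $J$ by increasing homeomorphisms, and assume that some $f\in A$ has no fixed point. Then there is a nonzero homomorphism $\tau:A\to\R$, unique up to a positive factor, such that $\tau(a)>0$ if and only if $a(x)>x$ for all $x\in J$. If $\tau$ is onto, the action is conjugate to the action by the translations $x\mapsto x+\tau(a)$.
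\end{lemma}

\bd
Lift an invariant probability measure on the circle $J/\langle f\rangle$ to a measure $\mu$ on $J$. Let $\varphi(x)$ be the signed measure of $[x_0,x)$. Then $\varphi(a(x))=\varphi(x)+\tau(a)$ defines $\tau$, and $\tau(a)=0$ exactly when $a$ has a fixed point. Two homomorphisms to $\R$ with the same signs are proportional. If $\tau$ is onto, the monotone map $\varphi$ is onto, hence continuous. The values which it takes more than once form a countable set invariant by all translations. So this set is empty.
\qed

\medskip
The next lemma uses a displacement estimate familiar from \cite{GL,BMNR}.

\begin{lemma}\label{bs}
Suppose that $a,b\in\Diff^1_+(S^1)$ satisfy $aba^{-1}=b^2$, and that $b$ has a fixed point. Then $S^1\setminus\Fix(b)$ has finitely many components.
\end{lemma}

\bd
Since $\Fix(b^2)=\Fix(b)$, the components are permuted by $a$. For a component $J$, put
$$\kappa(J)=|J|^{-1}\max_{x\in J}|b(x)-x|\in(0,1).$$
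If $J$ is short, then $a'$ is almost constant on $J$. Also $b'$ is close to $1$ on $aJ$, because it equals $1$ somewhere in $aJ$. From $a(b(x))-a(x)=b^2(a(x))-a(x)$ we get $\delta>0$ such that
$$\kappa(J)\ge\tfrac32\,\kappa(aJ)\quad\mbox{whenever }|J|<\delta .$$
As $\kappa$ is bounded, the sequence $a^{-j}J$ $(j\ge0)$ visits infinitely often the finite set of components of length at least $\delta$. So every orbit of components is finite and meets this set.
\qed

\medskip
{\sc Proof of Proposition \ref{fix}}.\ \
The solvable group $\Phi(H)$ preserves a probability measure, so the rotation number is a homomorphism on $H$. Each $v\in V$ is a commutator, hence $\Phi(v)$ has a fixed point. Moreover $v$ is conjugate to $2v$. By Lemma \ref{bs}, the set $\JJ(v)$ of the components of $S^1\setminus\Fix(\Phi(v))$ is finite. The group $V$ permutes $\JJ(v)$, and does so trivially because it is divisible. So $\JJ(v)$ consists of those components of $S^1\setminus\Fix(\Phi(V))$ on which $v$ acts nontrivially.

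Let $v\ne0$ and $\lambda>0$. On a given arc of $\JJ(v)\cup\JJ(\lambda v)$, the element $v+q\lambda v$ acts trivially for at most one integer $q$. For large $q$ we thus have
$$\JJ(v+q\lambda v)=\JJ(v)\cup\JJ(\lambda v).$$
The three elements here are conjugate in $H$, so the three sets $\JJ$ have the same cardinality. It follows that $\JJ(\lambda v)=\JJ(v)$. Applied to a basis of $V$, this proves the finiteness. It also shows that the divisible group of the homotheties $x\mapsto\lambda x$ permutes $\JJ(v)$, and hence preserves each of its arcs.

Let $\tau$ be the translation number of $V$ on such an arc. By conjugation, $\tau(\lambda v)$ has the sign of $\tau(v)$ for any $v\in V$ and $\lambda>0$. The additive map $\lambda\mapsto\tau(\lambda v)$ is therefore monotone, hence linear. So $\tau$ is a nonzero linear form on $\R^2$. It is onto and has a nonzero kernel, and Lemma \ref{tr} completes the proof.
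\qed

\section{Proof of Theorem \ref{T} for $\Diff^1(S^1)$ target}

\begin{lemma}\label{free}
For nontrivial $k_1,k_2,k_3\in\GG$ there is $g\in\GG$ such that $gk_ig^{-1}$ does not commute with $k_j$, for any $i$ and $j$.
\end{lemma}

\bd
Each of the nine conditions on $g$ is open in $\Diff^\infty(M)_0$, and $\GG$ is dense in this group. It suffices to show that each condition is dense. Suppose that one fails on a neighbourhood of $g$, and write $k=k_j$ and $k'=gk_ig^{-1}$. By analyticity, both have nowhere dense fixed point sets. So there is a ball $B$ disjoint from $kB$ and from $k'B$.

For any smooth $f$ close to the identity and supported in $B$, the map $k$ commutes with $k'$ and with $fk'f^{-1}$, hence with $f\cdot k'f^{-1}k'^{-1}$. This product equals $f$ on $B$ and $k'f^{-1}k'^{-1}$ outside $B$. Therefore
$$kfk^{-1}=k'f^{-1}k'^{-1}\quad\mbox{on }kB .$$
The left side preserves products in $f$, while the right side reverses them. So all such $f$ commute with one another, which is false.
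\qed

\medskip
The following consequence rests on the observation by which A. Le Boudec and N. Matte Bon \cite{LM} obtain a mixed identity in Thompson's group $T$.

\begin{lemma}\label{three}
In an action of $\GG$ by homeomorphisms on $S^1$ or $\R$, no three nontrivial elements are supported in three mutually disjoint compact intervals.
\end{lemma}

\bd
Let $k_i$ be such elements and $J_i$ the intervals. The action is nontrivial, hence faithful by Proposition \ref{simple}. Take any $g\in\GG$. If $gJ_1$ meets all three intervals, it contains one of them, and that one misses $gJ_2$. So in any case some $gJ_i$ is disjoint from some $J_j$. Then $gk_ig^{-1}$ commutes with $k_j$, contrary to Lemma \ref{free}.
\qed

\medskip
In Lemma \ref{three}, ``nontrivial'' refers to the homeomorphisms by which the elements act.

Now let $\Phi:\GG\to\Diff^1(S^1)$ be a nontrivial homomorphism. By Proposition \ref{simple}, it is injective and its image preserves the orientation. Regard $H$ as a subgroup of $\GG$, by Theorem \ref{TH}.

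By Proposition \ref{fix}, each orbit of $V$ is a point or an open arc, and at least one is an arc. Since the conjugates of $V$ generate $\GG$, the orbits of $\GG$ are connected. Let $N$ be an orbit of $\GG$ containing an arc. It is open, so it is an open arc or the whole circle.

Suppose first that $N$ is an arc, and fix one of its ends. By the finiteness in Proposition \ref{fix}, a neighbourhood of this end lies either in $\Fix(\Phi(V))$ or in a single component of its complement. In both cases a nontrivial element of $\GG$ is the identity near that end. The elements with this property form a normal subgroup. Hence all the elements of $\GG$ have compact support in $N$. By transitivity, a nontrivial element has three conjugates supported in disjoint intervals of $N$. This contradicts Lemma \ref{three}.

Suppose next that $N=S^1$. The action is minimal, and it is not conjugate to an action by rotations. By a theorem of Margulis and Ghys \cite[Section 5.2]{G2}, such an action is a finite cyclic cover of an action on a circle in which any proper closed arc can be mapped into any nonempty open arc. The quotient action is faithful by simplicity. By Proposition \ref{fix}, a nontrivial element acts on the quotient with support in a proper closed arc. Three suitable conjugates of it again contradict Lemma \ref{three}.
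\qed

\section{Proof of Theorem \ref{T} for $\Diff^2(\R)$ target}

By Propositions \ref{simple} and \ref{loop}, it remains to prove the following.

\begin{proposition}\label{line}
For $m\ge1$, the group $\LL_m$ does not embed in $\Diff^2_+(\R)$.
\end{proposition}

\begin{lemma}\label{kop}
Let $A$ be an abelian subgroup of $\Diff^2_+(\R)$ each of whose elements has a fixed point. Then $\Fix(A)\ne\emptyset$, and on each component of $\R\setminus\Fix(A)$ the action is conjugate to an action by translations.
\end{lemma}

\bd
Let $g$ be a $C^2$ diffeomorphism of $[0,1)$ without interior fixed point. By the theorems of Kopell and Szekeres \cite[Section 4.1]{N}, its $C^2$ centralizer lies in a flow which is simply transitive on $(0,1)$.

Let $J$ be a component of $\R\setminus\Fix(f)$, where $f\in A$. If some $g\in A$ does not preserve $J$, then $\overline J$ lies in a component $J'$ of $\R\setminus\Fix(g)$. The map $f$ is nontrivial on $J'$ and has a fixed point there. Since $J'$ has a finite endpoint, this contradicts the result just quoted. So $A$ preserves $J$, and the same result applied to $f$ on $J$ proves the lemma.
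\qed

\begin{lemma}\label{eig}
Let $\tau:I_k\to\R$ be nonzero and additive. Assume that for any positive $\lambda\in1+I_k$, the map $a\mapsto\tau(\lambda a)$ is a multiple of $\tau$. Then either $\tau$ vanishes on $I_{2k}$, or $\tau$ is a multiple of the evaluation at some $c\in(-1,1)$.
\end{lemma}

\bd
Any $s\in I_k$ is an integer multiple of some $\lambda-1$. So there is a number $\chi(s)$ such that $\tau(sa)=\chi(s)\tau(a)$ for all $a$. If $\chi=0$, the first alternative holds. If $\chi(s)\ne0$, then $\tau(ra)=\chi(s)^{-1}\chi(sr)\tau(a)$ for any $r\in R$. Thus $\chi$ extends to a unital ring homomorphism $R\to\R$, which is necessarily the identity on constants. Put $c=\chi(t)$. Since $t-c$ is not a unit, we have $|c|\le1$. Since $t-c$ divides $r-r(c)$, we have $\chi(r)=r(c)$. Finally $\chi(s)\ne0$ gives $|c|<1$, and the second alternative follows because $I_k$ is principal.
\qed

\medskip
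{\sc Proof of Proposition \ref{line}}.\ \
Assume $\LL_m\subset\Diff^2_+(\R)$. Conjugation by $h(\lambda)$ sends $x(a)$ to $x(\lambda^2a)$ and $y(b)$ to $y(\lambda^{-2}b)$. So Lemma \ref{eig} applies to the translation number of $X_k$ or $Y_k$ on any interval that is also preserved by $T_k$.

We first produce fixed points. Suppose that an element of $X_m$ has none, and let $\tau$ be the translation number of $X_m$ on $\R$. If $\tau$ were a multiple of an evaluation, its kernel would act trivially by Lemma \ref{tr}. So $\tau$ vanishes on $I_{2m}$. In any case, therefore, each element of $X_{2m}$ has a fixed point, and likewise for $Y_{2m}$. By Lemma \ref{kop}, both groups have nonempty fixed point sets.

Put $k=4m$, and suppose that $f=h(\lambda)\in T_k$ has no fixed point, say $f>\id$. The two sets just found are invariant by $f$, so they meet every interval $[u,f(u)]$. Hence $g\le f$ for all $g\in X_{2m}\cup Y_{2m}$. Write $\mu=\lambda^5=1+ab$ with $a,b\in I_{2m}$. The identity
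$$h(\mu)=y(-b/\mu)\,x(a)\,y(b)\,x(-a/\mu)$$
gives $f^5\le f^4$, which is absurd. So Lemma \ref{kop} applies to $X_k$, $Y_k$ and $T_k$.

Being divisible, each of these groups acts on each component of the complement of its fixed point set by a dense group of translations. In particular, $T_k$ fixes pointwise any closed nowhere dense invariant set. Applying this to the boundaries of $\Fix(X_k)$ and $\Fix(Y_k)$, we see that $T_k$ preserves every component of their complements. It normalizes a dense group of translations there, so it acts by affine maps.

Since $X_{2k}$ acts nontrivially, Lemma \ref{eig} gives a component $J$ of $\R\setminus\Fix(X_k)$ and $c\in(-1,1)$ with the following property. In a suitable coordinate on $J$, the element $x(a)$ is the translation by $a(c)$, and $h(\lambda)$ is affine with slope $\lambda(c)^2$. The abelian group $T_k$ then has a fixed point $p\in J$, which is repelling for $h_0=h(1+(1-t^2)^k)$. On any component of $\R\setminus\Fix(Y_k)$, the slope of $h_0$ is at most $1$, in either alternative of Lemma \ref{eig}. So $p$ is fixed by $Y_k$ as well.

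Consequently, an element $x(a)h(\lambda)y(b)$ of $\LL_k$ sends $p$ into $J$, and fixes $p$ if $a(c)=0$. Recall that $\LL_k$ and $\LL_k^c$ are generated by their elements of this form. It follows that the orbit $N$ of $p$ under $\LL_k$ is an open interval, and that $\LL_k^c$ fixes $p$. Being normal, $\LL_k^c$ fixes all of $N$. As the action on $\R$ is faithful, $N$ has a finite endpoint.

We have obtained a nontrivial $C^1$ action of $\LL_k/\LL_k^c\cong\SLt$ on a half open interval. By Thurston's stability theorem \cite{Th2}, a finitely generated perfect group has no nontrivial action of this kind. The preimage in $\SLt$ of the $(2,3,7)$ triangle group is finitely generated and perfect, and its normal closure is all of $\SLt$. This contradiction proves Proposition \ref{line}, and with it Theorem \ref{T}.
\qed

\end{document}
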